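# The large sieve for cusp forms of varying level, and the fifth and eighth moments of modular $L$-functions

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove the essentially optimal large sieve inequality for the family of all newforms with trivial character, with both the level and the archimedean parameter varying. We deduce the Lindelöf hypothesis on average for the eighth moment of this family. We then prove the Lindelöf hypothesis on average for the fifth moment at every individual level, uniformly in the archimedean parameter and without assuming the Ramanujan conjecture. In particular, $L(\frac12,\pi)\ll C(\pi)^{1/5+\varepsilon}$ for every cuspidal automorphic representation $\pi$ of $\mathrm{PGL}_2$ over $\mathbb Q$.

## 1. Introduction

Let $G=\mathrm{PGL}_2$. The letter $\pi$ denotes a cuspidal automorphic representation of $G(\mathbb A_{\mathbb Q})$, equivalently a holomorphic or Maass newform with trivial character. It has level $q_\pi$, normalized Hecke eigenvalues $\lambda_\pi(n)$ and spectral parameter $t_\pi$, with $t_\pi=i(k-1)/2$ in weight $k$. Put
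$$T_\pi=1+|t_\pi|,\qquad C(\pi)=q_\pi T_\pi^2 .$$
Let $\theta_v(\pi)=0$ if $\pi_v$ is tempered, and $\theta_v(\pi)=\theta$ if $\pi_v$ is a quadratic twist of the complementary series induced from $|\cdot|^\theta$. By [KS], $0\le\theta_v(\pi)\le\vartheta:=7/64$.

**Theorem 1.** *Let $B\in\mathbb N$, $Q\ge B$ and $T,N,Z\ge1$. For all complex numbers $a_n$,*
$$\sum_{\substack{q_\pi\le Q,\ B\mid q_\pi\\ T_\pi\le T}}Z^{2\theta_\infty(\pi)}\Big|\sum_{n\le N}a_n\lambda_\pi(n)\Big|^2\ll_\varepsilon (QTNZ)^\varepsilon\Big(\frac{Q^2T^2}{B}+NZ\Big)\sum_{n\le N}|a_n|^2 .$$

For $B=Z=1$ the factor $Q^2T^2+N$ is the size of the family plus the length of the sum, which is best possible.

**Theorem 2.** *For $X\ge1$,*
$$\sum_{C(\pi)\le X}L(\tfrac12,\pi)^8\ll_\varepsilon X^{2+\varepsilon}.$$

**Theorem 3.** *For every $q\in\mathbb N$ and $T\ge1$,*
$$\sum_{q_\pi=q,\ T_\pi\le T}L(\tfrac12,\pi)^5\ll_\varepsilon (qT^2)^{1+\varepsilon}.$$
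*Since $L(\frac12,\pi)\ge0$ by [G], it follows that*
$$L(\tfrac12,\pi)\ll_\varepsilon C(\pi)^{1/5+\varepsilon}.$$

Both moment bounds are those predicted by the Lindelöf hypothesis. Weight 2 is included, so $L(E,1)\ll N_E^{1/5+\varepsilon}$ for every elliptic curve $E/\mathbb Q$ of conductor $N_E$.

### Previous results

*The large sieve.* For one level $q$, Deshouillers and Iwaniec [DI] obtained the factor $qT^2+N$. Summing over levels gives $Q^2T^2+QN$. The Rankin–Selberg method of Duke and Kowalski [DK], in the form due to Pascadi and Thorner [PT], gives $N+Q^4$ for bounded $T$. So for bounded $T$ these bounds are optimal only when $N\le Q$ or $N\ge Q^4$. Young [Yo] proved the optimal inequality for *Eisenstein series* of varying level.

*Moments over all levels.* Blomer, Humphries, Khan and Milinovich [BHKM] proved a sixth moment bound that is sharp in the level aspect. A sharp eighth moment was known for the different family $\Gamma_1(q)$ [CL].

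*The fifth moment.* Kıral and Young [KY] obtained $q^{1+\vartheta+\varepsilon}$ for prime $q$ and weights $4,6,8,10,14$. Blomer and Khan [BK] proved the same for Maass forms, and Yang [Ya] extended this to number fields. The best bound for prime $q$ was $q^{1+\vartheta/3+\varepsilon}$, for Maass forms [BHKM]. In the weight aspect at level 1, Khan [Kh] obtained $T^{2+2\vartheta+\varepsilon}$.

*Subconvexity.* The best exponent valid for all $\pi$ was $\frac5{24}+\frac{\vartheta}{12}=0.2174\ldots$ [Ya]. For Maass forms of prime level it was $\frac15+\frac{\vartheta}{15}=0.2072\ldots$ [BHKM]. The stronger exponent $\frac16$ is known in special families, such as those of [PY].

### The method

The main new idea is that a large sieve for Eisenstein series can be transferred to the whole spectrum. A form of level $q$ is a family of functions on $\mathbb P^1(\mathbb Z/q)$, parametrized by $\mathrm{SL}_2(\mathbb Z)\backslash\mathrm{SL}_2(\mathbb R)$. Young's theorem yields a large sieve for such functions (§2). We apply it at each point of the parameter space and integrate (§3). For a single level this reduces to the classical horocycle argument [I, Theorem 3.2].

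For prime $q$, the papers [KY, BK] reduce the normalized fifth moment roughly to
$$q^{-1/2}\sum_{\ell\le\sqrt q}\frac1\ell\sum_{q_\pi\mid\ell}L(\tfrac12,\pi)^4|\lambda_\pi(q)| .$$
The idea of exploiting the average over $\ell$ is from [BHKM]. Theorems 1 and 2 are exactly what Cauchy's inequality needs to bound this sum by $q^\varepsilon$.

To treat all $q$ and $T$ we give an independent reduction in §§4–8. It uses the symmetry of the integral of four Eisenstein series, as in [MV, Ya]. The fifth $L$-value is inserted by a Godement–Jacquet operator, which we show is positive on oldforms as well as newforms.

**Notation.** $F\lesssim F'$ means $F\ll_\varepsilon Y^{c\varepsilon}F'$ with $c$ absolute. In §§2–3, $Y$ is the product of the size parameters present. From §4 on, $Y$ is the number $X$ defined there. We write
$$n(x)=\begin{pmatrix}1&x\\0&1\end{pmatrix},\qquad \bar n(u)=\begin{pmatrix}1&0\\u&1\end{pmatrix},\qquad a(y)=\begin{pmatrix}y&0\\0&1\end{pmatrix},$$
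and $\mathsf e,\mathsf f,\mathsf h$ for the generators of $n(x),\bar n(u),a(e^r)$. Real matrices acting on row vectors are scaled to determinant 1. The spaces $[G]=G(\mathbb Q)\backslash G(\mathbb A)$ and $\Gamma_0(q)\backslash \mathrm{SL}_2(\mathbb R)$ have total mass 1. We write $gF$ or $R(g)F$ for the right translate of $F$, and $F_\pi$ for its projection to $\pi$.

## 2. A large sieve on the projective line

Young's theorem [Yo, Theorem 1.1], with his $T=1$, states that for $k\in\mathbb N$ and $R,N\ge 1$,
$$\int_{1/2}^1\sum_{\substack{R/2<r\le R\\(r,k)=1}}\ \sideset{}{^*}\sum_{\chi\,(r)}\ \sum_{\omega\,(k)}\Big|\sum_{\substack{N/2<ab\le N\\(a,b)=1}}\alpha_{a,b}\,\chi\omega(a)\overline{\chi\omega}(b)(a/b)^{it}\Big|^2dt\lesssim(R^2k+N)\sum|\alpha_{a,b}|^2 .$$
Here $a,b\geq1$, the character $\chi$ is primitive, and $\omega$ is any character modulo $k$. The inequality $|F(1)|^2\ll\int_{1/2}^1(|F|^2+|F'|^2)$ removes the integral. Dyadic summation and duality then give
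$$\sum_{\substack{ab\le N\\(a,b)=1}}\Big|\sum_{\substack{r\le R\\(r,k)=1}}\ \sideset{}{^*}\sum_{\chi\,(r)}\ \sum_{\omega\,(k)}\beta_{\chi,\omega}\,\chi\omega(a)\overline{\chi\omega}(b)\Big|^2\lesssim(R^2k+N)\sum|\beta_{\chi,\omega}|^2. \tag{2.1}$$

Give $\mathbb P_q=\mathbb P^1(\mathbb Z/q)$ the uniform probability measure. It has $\nu(q)=q\prod_{p\mid q}(1+1/p)$ points. Call a function on $\mathbb P_q$ *primitive* if it is orthogonal to all functions that factor through $\mathbb P_d$ for some proper divisor $d$ of $q$.

**Proposition 2.1.** *For each $q\le Q$ with $B\mid q$, let $f_q$ be a primitive function on $\mathbb P_q$. For $M\geq 1$, and uniformly in $g\in\mathrm{SL}_2(\mathbb R)$,*
$$\sum_{\substack{v\in\mathbb Z^2\ \mathrm{primitive}\\|vg|^2\le M}}\Big|\sum_qf_q(v)\Big|^2\lesssim\Big(\frac{Q^2}B+M\Big)\sum_q\|f_q\|^2 .$$

*Proof.* The action of $\mathrm{GL}_2(\mathbb Z)$ preserves primitivity. So we may assume that $z=g\cdot i=x+iy$ lies in the standard fundamental domain. For $v=(a,b)$ we then have
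$$|vg|^2=|az+b|^2/y\ge(2|z|-1)|ab|/y\ge|ab| .$$
The four vectors with $ab=0$ are acceptable, because $|f_q(v)|^2\le\nu(q)\|f_q\|^2$. By changing signs, it suffices to sum over coprime $a,b\ge1$ with $ab\le M$.

Let $d,e$ be coprime with $de\mid q$, and let $\xi$ be a character modulo $q/de$. Define
$$\mathbf e_{d,e,\xi}(a:b)=\mathbf 1_{d\mid a}\mathbf 1_{e\mid b}\,\xi(a/d)\,\bar\xi(b/e).$$
This function on $\mathbb P_q$ is supported on the $\varphi(q/de)$ points with $(a,q)=d$ and $(b,q)=e$. These functions form an orthogonal basis, so
$$f_q=\sum_{d,e,\xi} c_q(d,e,\xi)\,\mathbf e_{d,e,\xi},\qquad c_q(d,e,\xi)=\frac{\nu(q)}{\varphi(q/de)}\langle f_q,\mathbf e_{d,e,\xi}\rangle .$$

Write $q=dek\cdot q'$, where $dek$ is the largest divisor of $q$ composed of primes dividing $Bde$. Note that $B\mid dek$. Factor $\xi$ as a character $\omega$ modulo $k$ times a character modulo $q'$. Suppose the latter is induced by the primitive character $\chi$ modulo $r$, and put $q'=rh$.

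If $p\mid h$ and $p^2\mid q'$, then $\mathbf e_{d,e,\xi}$ factors through $\mathbb P_{q/p}$, and its coefficient vanishes. Hence we may assume that $h$ is squarefree and coprime to $r$.

For $p\mid h$, the local factor of $\mathbf e_{d,e,\xi}$ is the indicator function of $\mathbb F_p^\times\subset\mathbb P_p$. By primitivity we may subtract 1 from it without changing the inner product with $f_q$. The new local factor is supported on two points. For fixed $q,d,e,h$ the modified functions are orthogonal and have squared norm $\lesssim 1/(deh)$. Bessel's inequality gives
$$\sum_{\chi,\omega}|c_q(d,e,\xi)|^2\lesssim\frac{de}h\|f_q\|^2. \tag{2.2}$$

We now have
$$\sum_qf_q(a:b)=\sum_{d\mid a,\ e\mid b}\ \sum_{\substack{k\le Q\\ k\mid(Bde)^\infty}}\ \sum_{\substack{h\le Q\\ (h,ab)=1}}S_{d,e,k,h}(a/d,b/e),$$
where $S_{d,e,k,h}$ is an inner sum of the type in (2.1), with $R=Q/(dekh)$. For each $(a,b)$ there are $\lesssim1$ triples $(d,e,k)$. Apply Cauchy's inequality, with weights $1/h$ in the sum over $h$, and then (2.1) and (2.2). The sum to be estimated is
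$$\lesssim\sum_{d,e,k,h}h\Big(\frac{Q^2k}{(dekh)^2}+\frac M{de}\Big)\frac{de}h\sum_r\|f_{dekhr}\|^2 .$$
Since $dek\ge B$, the divisor bound completes the proof. ∎

## 3. Proofs of Theorems 1 and 2

Let $\psi\in\pi$ be smooth and fixed by $K_p=G(\mathbb Z_p)$ for all $p\nmid m$. Put $S=\{\infty\}\cup\{p\mid m\}$, and let $W_\psi$ be the Whittaker function of $\psi$. Rankin–Selberg theory and the estimate $L(1,\mathrm{Ad}\,\pi)=C(\pi)^{o(1)}$ give
$$\|\psi\|^2=(mC(\pi))^{o(1)}\int_{\mathbb Q_S^\times}|W_\psi(a(y))|^2\,d^\times y, \tag{3.1}$$
and the integral is $G(\mathbb Q_S)$-invariant. See [MV, §2.2] and [HL].

In particular, a smooth vector $W$ in the Whittaker model of $\pi_\infty$ gives a form $\psi_W$ that is new at every finite place. It satisfies
$$\psi_W(n(x)g)=\sum_{n\ne0}\frac{\lambda_\pi(|n|)}{\sqrt{|n|}}W(a(n)g)e(nx),\qquad\|\psi_W\|\lesssim\|W\| .$$

Fix a nonnegative $V\in C_c^\infty(0,\infty)$ with $V(1)=1$. By the theory of the Kirillov model there is a smooth vector $V_\pi$ with $V_\pi(a(y))=V(y)$. In that model
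$$\mathsf e=2\pi iy,\qquad\mathsf h=y\partial_y,\qquad \mathsf f=-(2\pi iy)^{-1}(\mathsf h^2-\mathsf h+\tfrac14+t_\pi^2).$$
Hence for $T_\pi\le T$ the vector $W=V_\pi$ satisfies
$$\|\mathcal DW\|\ll1\qquad\text{for }\mathcal D\in\{1,\ \mathsf h,\ T^{-2}\mathsf f,\ T^{-2}\mathsf f\mathsf h\}. \tag{3.2}$$

**Proof of Theorem 1.** For each $\pi$ in the family choose $b_\pi\in\mathbb C$ and a smooth vector $W_\pi$ satisfying (3.2). Put
$$F_q=\sum_{q_\pi=q}b_\pi\psi_{W_\pi},\qquad F=\sum_qF_q .$$

Let $\Gamma=\mathrm{SL}_2(\mathbb Z)$. Taking bottom rows identifies $\Gamma_0(q)\backslash\Gamma$ with $\mathbb P_q$. It also identifies $\Gamma_\infty\backslash\Gamma$ with the primitive vectors up to sign. For fixed $g$, the function $\gamma\mapsto\mathcal DF_q(\gamma g)$ on $\mathbb P_q$ is primitive, since a representation of conductor $q$ has no vector of lower level.

Let $z\ge1$ and
$$\Omega=\{g\in \mathrm{SL}_2(\mathbb R):\ |(0,1)\,g\,a(T^2)|^2\le4Nz/T^2\}.$$
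Fold the integral over $\Gamma_\infty\backslash\Omega$ and apply Proposition 2.1 at each point of $\Gamma\backslash\mathrm{SL}_2(\mathbb R)$:
$$\int_{\Gamma_\infty\backslash\Omega}|\mathcal DF|^2=\int_{\Gamma\backslash\mathrm{SL}_2(\mathbb R)}\sum_{\substack{\gamma\in\Gamma_\infty\backslash\Gamma\\ \gamma g\in\Omega}}\Big|\sum_q\mathcal DF_q(\gamma g)\Big|^2dg\lesssim\Big(\frac{Q^2}B+\frac{Nz}{T^2}\Big)\sum_\pi|b_\pi|^2. \tag{3.3}$$

Let $\widehat F_n(g)=\int_0^1F(n(x)g)e(-nx)\,dx$. For $1\le n\le N$ consider
$$g_n(u,r)=a\big(\tfrac1{nz}\big)\bar n(u)a(e^r),\qquad0\le u\le T^{-2},\quad0\le r\le1 .$$
Its bottom row is $\sqrt{nz}\,(ue^{r/2},e^{-r/2})$, so it lies in $\Omega$. Haar measure is proportional to $dx$ times Lebesgue measure on the bottom row, and the latter equals $\frac12nz\,du\,dr$. Sobolev's inequality in $u$ and $r$ gives
$$|\widehat F_n(g_n(0,0))|^2\ll T^2\sum_{\mathcal D}\iint|\widehat{\mathcal DF}_n(g_n(u,r))|^2\,du\,dr .$$
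Multiply by $nz$, sum over $n$, and apply Parseval's identity in $x$ and (3.3). The result is
$$\sum_{n\le N}\Big|\sum_\pi b_\pi\lambda_\pi(n)\,z^{1/2}W_\pi(a(1/z))\Big|^2\lesssim\Big(\frac{Q^2T^2}B+Nz\Big)\sum_\pi|b_\pi|^2 .$$

For the $\pi$ with $\theta_\infty(\pi)=0$, take $z=1$ and $W_\pi=V_\pi$. For the others, take $z=Z$ and the weight zero vector with $W_\pi(a(y))=\sqrt y\,K_{\theta_\infty}(2\pi y)$ for $y>0$. It satisfies (3.2), and $K_{\theta_\infty}(2\pi/Z)\gg Z^{\theta_\infty}$. Duality gives the theorem. ∎

**Moments.** Fix $j\le4$ and let $|a_n|\le1$. By the Hecke relations,
$$\Big(\sum_{n\le N}\frac{a_n\lambda_\pi(n)}{\sqrt n}\Big)^j=\sum_{\substack{d\le N^j\\(d,q_\pi)=1}}\frac1d\sum_{n\le N^j}\frac{b_d(n)\lambda_\pi(n)}{\sqrt n},$$
where $b_d(n)\lesssim1$ is independent of $\pi$. Apply Cauchy's inequality in $d$, drop the coprimality condition, and use Theorem 1. Summing over the family in that theorem, we get
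$$\sum_\pi\Big|\sum_{n\le N}\frac{a_n\lambda_\pi(n)}{\sqrt n}\Big|^{2j}\lesssim\frac{Q^2T^2}B+N^j. \tag{3.4}$$

For $\Re s=\frac12$ and $N=(QT^2|s|^2)^{1/2+\varepsilon}$, the approximate functional equation [IK, Theorem 5.3] gives
$$|L(s,\pi)|\lesssim1+\int_{\mathbb R}\Big|\sum_{n\le N}\lambda_\pi(n)n^{-s-\varepsilon-it}\Big|e^{-|t|}dt .$$
Therefore
$$\sum_\pi|L(s,\pi)|^{2j}\lesssim|s|^{j+1}\Big(\frac{Q^2T^2}B+(QT^2)^{j/2}\Big). \tag{3.5}$$
This extends to $\Re s\ge\frac12$ by the Phragmén–Lindelöf principle. Taking $j=4$, $B=1$, $Q=4X/T^2$ and summing over dyadic $T$ proves **Theorem 2**. ∎

## 4. Local preliminaries

The rest of the paper proves Theorem 3. Fix a small $\varepsilon>0$. We may assume that $qT$ is large, and it suffices to treat
$$\mathcal F=\{\pi:\ q_\pi=q,\ T/2<T_\pi\le T\}.$$
Put
$$\eta=(qT)^{-\varepsilon},\qquad\tau=T^2/\eta,\qquad X=q\tau,\qquad A=\begin{cases}0,&T\le100,\\4,&T>100.\end{cases}$$
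Note that $\tau\lesssim1$ when $A=0$.

Let $\mathbf q$ be the idele with $\mathbf q_\infty=1/\tau$ and $\mathbf q_p=q$ for all $p$. Put
$$w=\begin{pmatrix}0&-1\\ \mathbf q&0\end{pmatrix},\qquad g'=w^{-1}gw .$$
In $G(\mathbb A)$ we have $w^2=1$. For $g=\left(\begin{smallmatrix}a&b\\c&d\end{smallmatrix}\right)\in G(\mathbb Q_v)$ define
$$H_v(g)=\frac{\max(|a|,|b|,|c|,|d|)^2}{|\det g|},\qquad\mathcal N_v(g)=\max(H_v(g),H_v(g'))=\frac{\max(|a|,|b|,|c/\mathbf q_v|,|d|)^2}{|\det g|}.$$
A subscript $f$ denotes the product over the finite places, and no subscript the product over all places. We normalize Haar measure on $G(\mathbb A_f)$ so that the Hecke congruence subgroup $K_0(q)$ has volume 1.

In the Bruhat–Tits tree of $G(\mathbb Q_p)$, let $o$ be the vertex fixed by $K_p$, and let $o'=wo$. Then $H_p(g)=p^{d(o,go)}$ and $H_p(g')=p^{d(o',go')}$. The segment $[o,o']$ has length $v_p(q)$, and its pointwise stabilizer is the $p$-component $K_0$ of $K_0(q)$.

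**Lemma 4.1.** *(a) The distance between $[o,go]$ and $[o',go']$ is at least $v_p(q)-v_p(\mathcal N_f(g))$.*

*(b) For $m\in\mathbb N$,*
$$\int_{\mathcal N_f(g)=m}(H_f(g)H_f(g'))^{-1/2}dg\ll m^\varepsilon,\qquad\text{and hence}\qquad\mathrm{vol}\{\mathcal N_f=m\}\ll m^{1+\varepsilon}.$$

*Proof.* Put $n=v_p(q)$, $d_1=d(o,go)$, $d_2=d(o',go')$ and $j=\max(d_1,d_2)$. For $y\in[o,go]$ and $y'\in[o',go']$ we have
$$2n=d(o,o')+d(go,go')\le d_1+d_2+2d(y,y').$$
This proves (a).

For (b) we count the pairs $(go,go')$ with given $d_1,d_2$. The convex hull of the four points arises from $[o,o']$ by attaching a path of length $r_1\le j$ that ends at $go$, and then a path of length $r_2\le j$ that ends at $go'$. Each attaching point can be chosen in $O(j+1)$ ways. The closed walk $o,o',go',go,o$ covers every edge of the hull at least twice, so $r_1+r_2\le(d_1+d_2)/2$. The count is therefore $\ll(j+1)^4p^{(d_1+d_2)/2}$, and it equals 1 if $j=0$. Multiplying over $p$ gives (b). ∎

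In the next two lemmas, $\sigma$ is a local component of a cuspidal or unitary Eisenstein representation, with exponent $\theta\le\vartheta$. Put $\beta=\frac12-\theta-\varepsilon$. We use the standard fact that each $K_v$-finite matrix coefficient of $\sigma$ is $O(H_v(g)^{-\beta})$, with a constant depending on the coefficient.

**Lemma 4.2.** *(a) Let $I,I'$ be segments or vertices of the tree, at distance at least $m$. Let $P,P'$ be the projections in $\sigma$ onto the vectors fixed by their pointwise stabilizers. Then $\|PP'\|\ll_\varepsilon p^{-\beta m}$.*

*(b) At the real place, $|\langle\sigma(g)v,v'\rangle|\ll_\varepsilon H_\infty(g)^{-\beta}$ for unit $\mathrm{SO}(2)$-eigenvectors $v,v'$.*

*Proof.* (a) We may assume the distance is exactly $m\ge1$. Let $y$ be a vertex, and let $h$ be Haar distributed in the stabilizer of $I$. Let $i$ be the number of edges that the path from $I$ to $hy$ shares with the convex hull of $I\cup I'$. Then
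$$d(hy,I')\ge d(y,I)+m-2i .$$
The stabilizer is transitive on the vertices with a given projection to $I$ and a given distance from $I$. So for $l\geq1$ the $l$-th vertex of the path is uniformly distributed among at least $p^l/2$ vertices. At most two of these lie in the hull. Thus $i\ge l$ has probability at most $4p^{-l}$, and
$$\mathbb E\,p^{-\beta d(hy,I')}\le\lambda\,p^{-\beta d(y,I)},\qquad\lambda=\frac{4p^{-\beta m}}{1-2^{-2\varepsilon}} .$$

The same holds with $I$ and $I'$ exchanged. Iterating gives $\langle(PP')^lv,v\rangle\ll\lambda^{2l}$ for every smooth $v=Pv$, with a constant independent of $l$. By the spectral theorem $\|PP'P\|\le\lambda^2$. This last device is from [CHH].

(b) This is standard [MV, §2.5]. It also follows from the same iteration, using the positive spherical function $\Xi\asymp H_\infty^{-\beta}$ and the identity $\int\Xi(xky)\,dk=\Xi(x)\Xi(y)$. ∎

These are bounds for operator norms. They therefore multiply over places and pass to direct integrals.

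**Lemma 4.3.** *The operator $\zeta_p(2)\int_{G(\mathbb Q_p)}\mathcal N_p(g)^{-1}\sigma(g)\,dg$ is positive semidefinite. If $\sigma$ has conductor exponent $v_p(q)\ge1$, it acts on the newvector by a scalar $\ge2/9$.*

*Proof.* The integral converges absolutely on matrix coefficients, since $\mathcal N_p\ge H_p$ and $\beta>0$. We use induction on $n=v_p(q)$. For $n=0$ the operator is $L(\frac12,\sigma)>0$ times the projection onto the spherical vectors.

Let $n\ge1$. Put $\alpha=\max(|a|,|d|)$ and $\delta=\max(|b|,p^n|c|)$, and define
$$M_n(g)=\mathcal N_p(g)^{-1}=\frac{|\det g|}{\max(\alpha,\delta)^2},\qquad M_n^\flat(g)=\frac{|\det g|}{\max(\alpha,\delta/p)^2}.$$
Then
$$M_n-p^{-2}M_n^\flat=(1-p^{-2})\,M_n\mathbf 1_{\alpha\ge\delta}. \tag{4.1}$$

The set $\{\alpha\ge\delta\}$ is the disjoint union of the double cosets $K_0a(p^j)K_0$ with $j\in\mathbb Z$. The $j$-th has volume $p^{|j|}$, and $M_n=p^{-|j|}$ on it. So, with $P$ the projection onto the $K_0$-fixed vectors,
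$$\sigma(M_n\mathbf 1_{\alpha\ge\delta})=S:=\sum_{j\in\mathbb Z}P\sigma(a(p^j))P .$$
We have $S\ge0$, because an absolutely summable positive definite sequence has nonnegative sum.

If $n\ge2$, then $M_n^\flat$ is the conjugate of $M_{n-2}$ by $a(p)$. By induction and (4.1), $\zeta_p(2)\sigma(M_n)\ge S$.

If $n=1$, then $M_1^\flat(g)=pM_1(gw)$, and (4.1) reads
$$\zeta_p(2)\sigma(M_1)\big(1-p^{-1}\sigma(w)\big)=S .$$
The self-adjoint involution $\sigma(w)$ commutes with $\sigma(M_1)$, so $\zeta_p(2)\sigma(M_1)\ge\frac23S$.

Finally, on a newvector with Hecke eigenvalue $\lambda(p)$ we have $S=\sum_j(\lambda(p)/\sqrt p)^{|j|}\ge\frac13$, since $|\lambda(p)|\le p^{-1/2}$. ∎

## 5. Packets of Eisenstein series

For even $k$ and $v=(c,d)\in\mathbb R^2\setminus\{0\}$ put
$$f_{k,s}(v)=|v|^{-1-2s}\Big(\frac{d-ic}{|v|}\Big)^k,\qquad\Gamma_k(s)=\pi^{-1/2-s}\Gamma\big(\tfrac12+s+\tfrac{|k|}2\big),$$
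$$E_k(g,s)=\tfrac12\Gamma_k(s)\sum_{0\ne v\in\mathbb Z^2}f_{k,s}(vg).$$
We regard $E_k(s)$ as a function of level 1 on $[G]$. It is even in $s$ and holomorphic, apart from simple poles at $\pm\frac12$ when $k=0$. Its constant term is $c_k(s)y^{1/2+s}+c_k(-s)y^{1/2-s}$, where $c_k(s)=\Gamma_k(s)\zeta(1+2s)$.

A *packet of height* $Y\ge1$ is a function
$$\mathcal E=\frac1{2\pi i}\int_{(0)}s\,h(s)e^{s^2}Y^{-s}E_k(s)\,ds,$$
where $k$ and the polynomial $h$ belong to a fixed finite set. By the raising and lowering relations, Lie derivatives and complex conjugates of packets are linear combinations of packets of the same height.

Packets lie in the continuous spectrum, and
$$\|\mathcal E\|_2\ll1,\qquad\|\mathcal E\|_\infty\ll Y^{1/2}. \tag{5.1}$$
The first bound is Plancherel's theorem, since $sc_k(s)$ is regular at 0. For the second, work in the standard fundamental domain. The nonconstant Fourier terms contribute $O(1)$. A contour shift, crossing at most a simple pole at $\pm\frac12$, bounds the constant term by $\sqrt y\min(1,\sqrt{Y/y})$.

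By Lemma 4.2, any two packets satisfy
$$\langle g\mathcal E,\mathcal E'\rangle\ll H(g)^{-1/2+\varepsilon}. \tag{5.2}$$

Put $\mathcal L(\pi)=\int_{\mathbb R}|L(\frac12+\varepsilon+it,\pi)|^2e^{-|t|}dt$.

**Lemma 5.1.** *Let $\mathcal E,\mathcal E'$ be packets and $g\in G(\mathbb A)$. Then $(\mathcal E\cdot g\mathcal E')_\pi=0$ unless $q_\pi\mid H_f(g)$, and*
$$\|(\mathcal E\cdot g\mathcal E')_\pi\|\ll(H(g)C(\pi))^{O(\varepsilon)}H(g)^{-1/2}\Big(1+\frac{T_\pi^2}{H_\infty(g)}\Big)^{-5}\mathcal L(\pi).$$

*Proof.* The product is fixed by a conjugate of $K_0(H_f(g))$, which gives the first claim.

For the bound we argue as in [MV]. Let $S$ consist of $\infty$ and the primes dividing $H_f(g)$. Let $\psi\in\pi$ be a smooth unit vector, unramified outside $S$. Unfolding shows that $\int\psi\,E_{k_1}(s_1)\,gE_{k_2}(s_2)$ is a constant times
$$\Gamma_{k_2}(s_2)\zeta_S(1+2s_2)\prod_\pm L^S(\tfrac12+s_2\pm s_1,\pi)\int_{K_S}f(\kappa g)\int_{\mathbb Q_S^\times}W_\psi(a(y)\kappa)W_1(a(-y)\kappa)|y|^{s_2-\frac12}d^\times y\,d\kappa .$$
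Here $K_S$ is the standard maximal compact subgroup of $G(\mathbb Q_S)$ and $W_1$ is the Whittaker function of $E_{k_1}(s_1)$. The function $f$ is the section defining $E_{k_2}(s_2)$, normalized to have modulus 1 on $K_S$.

Take $\Re s_1=0$ and $\Re s_2=\varepsilon$, and apply Cauchy's inequality in $y$. We use three estimates:

- The integral of $|W_\psi|^2$ is controlled by (3.1).
- The integral of $|W_1|^2|y|^{2\varepsilon-1}$ is $O_\varepsilon(1)^{|S|}e^{O(|s_1|)}$. At a prime $p$ this follows from the bound $(i+1)p^{-i/2}$ for the local factor of $W_1$ at $y=p^i$.
- The integral $\int_{K_S}|f(\kappa g)|\,d\kappa$ is a spherical function, and is $\ll H(g)^{-1/2+O(\varepsilon)}$.

Integrating over $s_1,s_2$ proves the bound without the factor involving $T_\pi$.

By Leibniz's rule, the Casimir operator maps $\mathcal E\cdot g\mathcal E'$ to a combination of products of the same kind. The coefficients are $\ll\|\mathrm{Ad}(g_\infty^{-1})\|\ll H_\infty(g)$. On $\pi$ this operator is the scalar $-(\frac14+t_\pi^2)$. Applying it five times gives the remaining factor. ∎

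Let $\Pi_r$ be the projection onto the part of the continuous spectrum that is unramified at all $p\mid r$.

**Lemma 5.2.** *Let $\mathcal E,\mathcal E'$ be packets of heights $Y,Y'$. If $r\mid H_f(g)$ and $(r,H_f(g)/r)=1$, then*
$$\|\Pi_r(\mathcal E\cdot g\mathcal E')\|\ll r^{-1/4+O(\varepsilon)}(YY')^{1/4}.$$

*Proof.* Consider a tempered unramified representation of $G(\mathbb Q_p)$. By oldform theory, the vectors fixed by the stabilizer of $[o,go]$ are spanned by the unit spherical vectors $v_i$ attached to the vertices of this segment. Parseval's identity in the Kirillov model gives
$$\Big\|\sum c_iv_i\Big\|^2\asymp\int_{|z|=1}\frac{|\sum c_iz^i|^2\,|dz|}{|1-\lambda(p)p^{-1/2}z+p^{-1}z^2|^2}\asymp\sum|c_i|^2,$$
with absolute constants.

Let $\psi$ be the unit vector in the direction of $\Pi_r(\mathcal E\cdot g\mathcal E')$. It follows that $\psi=\sum_{d\mid r}\psi_d$ with $\|\psi_d\|\ll r^\varepsilon$. Here, for each $p\mid r$, the vector $\psi_d$ is fixed by the stabilizer of the vertex $x_p\in[o,go]$ at distance $v_p(d)$ from $o$.

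The function $\bar{\mathcal E}\psi_d$ is fixed by the stabilizers of the segments $[o,x_p]$. The function $g\mathcal E'$ lies in the continuous spectrum and is fixed by the stabilizer of $go$. By Lemma 4.2 and (5.1),
$$\langle\mathcal E\cdot g\mathcal E',\psi_d\rangle=\langle g\mathcal E',\bar{\mathcal E}\psi_d\rangle\ll r^{O(\varepsilon)}(d/r)^{1/2}Y^{1/2}.$$
By symmetry it is also $\ll r^{O(\varepsilon)}d^{-1/2}Y'^{1/2}$. Take the geometric mean and sum over $d$. ∎

## 6. The central value as a positive operator

Let $\phi$ be a smooth probability density on $G(\mathbb R)$, obtained by rescaling a fixed bump function to the set
$$\{n(x)a(y)\bar n(u):\ |x|,|y-1|\le\eta,\ |u|\le1/\tau\}.$$
This set is an archimedean analogue of $K_0(q)$, as in [JN]. Put $\Delta(x)=(1+x/\sqrt X)^{-10}$.

**Proposition 6.1.** *There are functions $\kappa_1,\kappa_2$ on $G(\mathbb A)$ with*
$$\kappa_i(g)\lesssim\tau\,\mathcal N_\infty(g)^{-A}\,\mathcal N(g)^{-1}\Delta(\mathcal N(g)) \tag{6.1}$$
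*such that $\mathcal A=R(\kappa_1)+R(\kappa_2)R(w)$ has the following properties on $K_0(q)$-fixed vectors.*

*(i) It is positive semidefinite on every cuspidal and every unitary Eisenstein representation, except possibly on the Eisenstein representations of conductor 1 when $A=0$.*

*(ii) For $\psi\in\pi\in\mathcal F$ we have $L(\frac12,\pi)\|\pi(\phi)\psi\|^2\lesssim\langle\mathcal A\psi,\psi\rangle$.*

*Proof.* **The test function.** Call a function on $M_2(\mathbb R)$ *adapted* if it equals $\tau F(a,b,\tau c,d)$, where each Schwartz seminorm of $F$ is $\ll\eta^{-O(1)}$. Only boundedly many seminorms will be used.

Put $\Phi_0(x)=(\phi^**\phi)(x)\rho(\det x)$, where $\rho\in C_c^\infty(0,\infty)$ is fixed and $\int\rho(z^2)z^2d^\times z=1$. On the support of $\Phi_0$, the fields $\mathsf e,\mathsf h,\tau^{-1}\mathsf f$ and the Euler field form a uniformly smooth frame in the coordinates $(a,b,\tau c,d)$. Applying any of them costs at most $O(\eta^{-1})$. Hence $\Phi_0$ is adapted, and so is
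$$\Phi_\infty=(\tau^{-1}\Box)^A({\det}^A\Phi_0),\qquad\Box=\partial_a\partial_d-\partial_b\partial_c .$$
Let $\Phi_f$ be the indicator function of $\{x\in M_2(\widehat{\mathbb Z}):q\mid c\}$, and put $\Phi=\Phi_\infty\Phi_f$.

Let $\Phi^\vee$ be the Fourier transform of $\Phi$ for the pairing $x_{22}y_{11}+x_{11}y_{22}-x_{12}y_{21}-x_{21}y_{12}$. A change of variables gives
$$\Phi^\vee(x)=X^{-1}\Phi'(xw),\qquad\Phi'=\Phi_\infty'\Phi_f,$$
where $\Phi_\infty'$ is $\det^A$ times an adapted function. Thus both $\Phi_\infty$ and $\Phi'_\infty$ are
$$\lesssim\tau|\det x|^A(1+|a|+|b|+\tau|c|+|d|)^{-100}. \tag{6.2}$$

**The zeta integral.** Let $\sigma$ be cuspidal or unitary Eisenstein, with spectral parameter $t$. On its $K_0(q)$-fixed vectors consider
$$\mathcal Z(s,\Phi)=\int_{\mathrm{GL}_2(\mathbb A)}\Phi(x)|\det x|^{s+1/2}\sigma(x)\,d^\times x=L^{(q)}(s,\sigma)\bigotimes_{v\mid q\infty}\mathcal Z_v(s,\Phi_v).$$
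By the local theory of Godement and Jacquet [GJ, J], $\mathcal Z_p(s,\Phi_p)/L(s,\sigma_p)$ is a polynomial in $p^{\pm s}$, and
$$\mathcal Z_v(1-s,\Phi_v^\vee)=\gamma(s,\sigma_v)\mathcal Z_v(s,\Phi_v).$$
In this form of the functional equation we have used that the central character is trivial. With the functional equation of $L(s,\sigma)$ we obtain
$$\mathcal Z(1-s,\Phi)=X^{s-1/2}\mathcal Z(s,\Phi')\sigma(w). \tag{6.3}$$

For a matrix coefficient $F$ of $\sigma_\infty$, Capelli's identity reads $\Box(\det^\alpha F)=((\alpha+\frac12)^2+t^2)\det^{\alpha-1}F$. Integrating by parts gives
$$\mathcal Z_\infty(s,\Phi_\infty)=\tau^{-A}\prod_{j=1}^A\big((s-j)^2+t^2\big)\,\mathcal Z_\infty(s,\Phi_0),\qquad\mathcal Z_\infty(\tfrac12,\Phi_0)=\sigma(\phi)^*\sigma(\phi). \tag{6.4}$$

The function $L(s,\sigma)$ has poles only if $\sigma$ is Eisenstein of conductor 1, and then they are at $s=1\pm it$. When $A=4$ they are cancelled by the factor $j=1$ in (6.4); compare the use of zeros of the weight function in [KY]. So in all the cases claimed in (i), $\mathcal Z(s,\Phi)$ is entire and of polynomial growth in vertical strips. By (6.3),
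$$\mathcal Z(\tfrac12,\Phi)=\frac1{2\pi i}\int_{(2)}\Big(\mathcal Z(\tfrac12+s,\Phi)+\mathcal Z(\tfrac12+s,\Phi')\sigma(w)\Big)X^{s/2}e^{s^2}\frac{ds}s=\sigma(\kappa_1)+\sigma(\kappa_2)\sigma(w).$$
Here
$$\kappa_1(g)=\frac1{2\pi i}\int_{(2)}\frac{\zeta(2+2s)}{\mathcal N_f(g)^{1+s}}\int_{\mathbb R^\times}\Phi_\infty(zg_\infty)|\det zg_\infty|^{1+s}d^\times z\ X^{s/2}e^{s^2}\frac{ds}s,$$
and $\kappa_2$ is the same with $\Phi'_\infty$. By (6.2), the inner integral is $\lesssim\tau\mathcal N_\infty(g)^{-1-A-\Re s}$ for $0<\Re s\le10$. Taking $\Re s=\varepsilon$ or $\Re s=10$ gives (6.1).

**Positivity.** We have $L^{(q)}(\frac12,\sigma)\ge0$. For cuspidal $\sigma$ this follows from [G], and for Eisenstein $\sigma$ the value has the form $|L^{(q)}(\frac12+it,\chi)|^2$. The operators $\mathcal Z_p(\frac12,\Phi_p)$ are those of Lemma 4.3.

It remains to consider $\prod_{j\le A}((j-\frac12)^2+t^2)$. This is positive for the principal and complementary series. In weight $k$ it vanishes if $k\le2A$, and is otherwise positive because $A$ is even. This proves (i). For $\pi\in\mathcal F$ the product is $\gg T^{2A}=(\eta\tau)^A$, and Lemma 4.3 then gives (ii). ∎

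## 7. The main estimate

**Proposition 7.1.** *Let $\mathcal E_1,\mathcal E_2$ be packets of heights $Y_1,Y_2$ with $Y_1Y_2\le\sqrt X$, and put $\Theta=\mathcal E_1\cdot w\mathcal E_2$. Then*
$$\sum_{\pi\in\mathcal F}L(\tfrac12,\pi)\|\pi(\phi)\Theta_\pi\|^2\lesssim1 .$$

*Proof.* Divide $G(\mathbb A)$ into the shells
$$\mathcal S(m,U)=\{g:\ \mathcal N_f(g)=m,\ U/2\le\mathcal N_\infty(g)<U\},\qquad m\in\mathbb N,\quad U=1,2,4,\dots$$
Write $m=B\ell$ with $B\mid q^\infty$ and $(\ell,q)=1$, and put $D=q/(q,B)$. Then
$$D\tau\ge X/B .$$
We suppress factors $(mUT_\pi)^{O(\varepsilon)}$, which are absorbed by the decay in the sums below.

The real component of a shell has volume $\lesssim\tau^{-1}U^{1+A/4}$, and on it $H_\infty(g),H_\infty(g')\gtrsim U^{1-A/4}$. For $A=0$ this follows from $\tau\lesssim1$ and $\mathrm{vol}\{H_\infty\le U\}\ll U$. For $A=4$, the box $|a|,|b|,\tau|c|,|d|\ll\sqrt U$ has Lebesgue measure $\ll U^2/\tau$, and the lower bound is trivial. So (6.1) and Lemma 4.1 give
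$$\int_{\mathcal S(m,U)}|\kappa_i|\lesssim U^{-A/2}\Delta(mU),\qquad\int_{\mathcal S(m,U)}\frac{|\kappa_i(g)|\,dg}{\sqrt{H(g)H(g')}}\lesssim U^{-A/2}\frac{\Delta(mU)}{mU}. \tag{7.1}$$

We first prove
$$|\langle\mathcal A\Theta,\Theta\rangle|\lesssim1. \tag{7.2}$$

**Step 1: regrouping.** We have $w\Theta=\mathcal E_2\cdot w\mathcal E_1$. So it suffices to bound the integral against $|\kappa_i(g)|$ of the absolute value of
$$\langle g(\mathcal E_3\cdot w\mathcal E_4),\Theta\rangle=\langle u,wu'\rangle,\qquad u=\bar{\mathcal E}_1\cdot g\mathcal E_3,\quad u'=\mathcal E_2\cdot g'\bar{\mathcal E}_4,$$
where $(\mathcal E_3,\mathcal E_4)$ is a permutation of $(\mathcal E_1,\mathcal E_2)$. All these functions are bounded, and we expand $\langle u,wu'\rangle$ spectrally.

At each prime, $u$ is fixed by the stabilizer of $[o,go]$, and $wu'$ by that of $[o',go']$. Put
$$\Lambda_\sigma=\tau^{\theta_\infty(\sigma)}\prod_{p^i\|D}p^{\,i\theta_p(\sigma)} .$$
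We claim that the contribution of a cuspidal or Eisenstein constituent $\sigma$ is bounded by the factor
$$U^{A/2}(D\tau)^{-1/2}\Lambda_\sigma \tag{7.3}$$
times the product of the bounds that Lemma 5.1 or 5.2 gives for the projections of $u$ and $u'$.

At the finite places this follows from Lemmas 4.1(a) and 4.2(a). If $A=0$, nothing is needed at the real place. If $A=4$, decompose both vectors into $\mathrm{SO}(2)$-types and use Lemma 4.2(b), noting that $H_\infty(w)=\tau$. The sum of the norms of the components of a vector $v$ is $\ll\|v\|+\|(\mathsf e-\mathsf f)v\|$. Moreover $(\mathsf e-\mathsf f)u$ is a combination of functions of the same shape as $u$, with coefficients $O(U)$, and likewise for $u'$. This accounts for the factor $U^2$ and proves the claim.

**Step 2: the residual spectrum.** The function $u$ is fixed by a conjugate of $K_0(H_f(g))$, so only the constant function contributes. By (5.2) and (7.1), its total contribution is
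$$\lesssim\sum_{m,U}\frac{\Delta(mU)}{mU}\lesssim1 .$$

**Step 3: the continuous spectrum.** Write $\ell=cr$, where $r$ is the product of the primes dividing $\ell$ exactly once and $c$ is squarefull. An Eisenstein representation of $G$ has square conductor. Hence the continuous parts of $u$ and $u'$ are $\Pi_ru$ and $\Pi_ru'$. By Lemma 5.2, (7.1) and (7.3), the total contribution is
$$\lesssim(Y_1Y_2)^{1/2}\sum_{m,U}\Delta(mU)\Big(\frac B{Xr}\Big)^{1/2}.$$
Now
$$\sum_{m\le M}(B/r)^{1/2}\ll\sum_{B,c\le M}(M/c)^{1/2}\ll(qM)^\varepsilon M^{1/2}.$$
So the contribution is $\lesssim(Y_1Y_2)^{1/2}X^{-1/4}\le1$.

**Step 4: the cuspidal spectrum.** By Lemma 5.1, (7.1) and (7.3), the total contribution is
$$\lesssim\sum_{B,U}(D\tau)^{-1/2}\sum_{(\ell,q)=1}\frac{\Delta(B\ell U)}{B\ell U}\sum_{q_\pi\mid B\ell}\Big(1+\frac{T_\pi^2}U\Big)^{-10}\Lambda_\pi\mathcal L(\pi)^2. \tag{7.4}$$

Fix $B$ and $U$. Let $\ell_\pi$ be the part of $q_\pi$ prime to $q$. Restrict to dyadic ranges $L/2<\ell_\pi\le L$ and $U'/2<\max(U,T_\pi^2)\le U'$. Such $\pi$ lie in
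$$\mathcal G=\{\pi:\ q_\pi\mid B\ell\text{ for some }\ell\le L,\ T_\pi^2\le U'\}.$$
The eighth moment bound, (3.5) with $j=4$, gives
$$\sum_{\pi\in\mathcal G}\mathcal L(\pi)^4\lesssim(BLU')^2. \tag{7.5}$$
We claim that
$$\sum_{\pi\in\mathcal G}\Lambda_\pi^2\lesssim BL^2U'+D\tau. \tag{7.6}$$

To see this, let $d$ be the part of $D$ at the primes where $\pi$ is not tempered. There is a real character $\chi$ of conductor dividing $4d$ such that $\pi'=\pi\otimes\chi$ is unramified at all $p\mid d$ and $q_{\pi'}\mid q_\pi$. In particular $\pi'\in\mathcal G$. The Satake parameters of $\pi'$ at $p\mid d$ are real and of equal sign, so $|\lambda_{\pi'}(p^i)|\ge p^{i\theta_p(\pi)}$. Hence
$$\Lambda_\pi\le\tau^{\theta_\infty(\pi')}|\lambda_{\pi'}(d)| .$$
There are $\lesssim1$ pairs $(d,\chi)$. Also $B'=(q_{\pi'},B)$ satisfies $B'\mid q_{\pi'}$ and $q_{\pi'}\le B'L$. For each $B'\mid B$, apply Theorem 1 with $Q=B'L$, $Z=\tau$ and $a_n=\mathbf 1_{n=d}$. This gives (7.6).

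In (7.4), the sum over the multiples $\ell$ of $\ell_\pi$ is $\lesssim\Delta(BLU)/(BLU)$. By Cauchy's inequality, (7.5), (7.6) and $D\tau\ge X/B$, the dyadic piece is
$$\lesssim\Delta(BLU)\Big(\frac U{U'}\Big)^{9}\Big(1+\frac{B^2L^2U'}X\Big)^{1/2}\ll\Big(1+\frac{BLU}{\sqrt X}\Big)^{-9}\Big(\frac U{U'}\Big)^8 .$$
The sum of this over $B\mid q^\infty$ and dyadic $L$, $U$ and $U'\geq U$ is $\lesssim1$. This proves (7.2).

**Step 5: positivity.** Now expand $\langle\mathcal A\Theta,\Theta\rangle$ spectrally, noting that $\Theta$ is fixed by $K_0(q)$. By Proposition 6.1 and (7.2), it remains only to bound the terms that are not known to be nonnegative.

By (7.1), $\|\kappa_i\|_1\lesssim X^{1/2}$. By (5.2), $|\langle\Theta,1\rangle|^2\lesssim X^{-1}$. So the constant function contributes $\lesssim X^{-1/2}$.

Finally suppose that $A=0$, so that $X\lesssim q$. The Eisenstein representations of conductor 1 lie in the range of $\Pi_q$, and Lemma 5.2 gives
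$$\|\Pi_q\Theta\|^2\lesssim q^{-1/2}(Y_1Y_2)^{1/2}\lesssim X^{-1/4}.$$
Apply Lemma 4.2(a) at the primes dividing $\ell$, together with (7.1). This shows that the norm of $\mathcal A$ on the $K_0(q)$-fixed continuous spectrum is
$$\lesssim\sum_{m,U}\Delta(mU)\ell^{-1/2}\lesssim X^{1/4}.$$
So these representations contribute $\lesssim1$. ∎

## 8. Proof of Theorem 3

For $\pi\in\mathcal F$ let $W=\pi_\infty(\phi)^*V_\pi$ and $\psi=\psi_W$, in the notation of §3. Since $\pi$ is stable under complex conjugation and $\|\psi_{V_\pi}\|\lesssim1$,
$$\Big|\int_{[G]}\psi\,\Theta\Big|\lesssim\|\pi(\phi)\Theta_\pi\|. \tag{8.1}$$
For $k\in\{0,\pm2\}$ define
$$\mathcal P_k(s_1,s_2)=\int_{[G]}\psi\cdot E_0(s_1)\cdot wE_k(s_2).$$
This function is entire, and even in each variable.

**Unfolding.** On $\mathrm{SL}_2(\mathbb R)$ the function $wE_k(s)$ is
$$\pm E_k(a(q)\,g\,a(\tau),s)=\pm\tfrac12\Gamma_k(s)q^{1/2+s}\sum_{(c,d)\ne0}f_{k,s}\big((qc,d)\,g\,a(\tau)\big).$$
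For $1<e\mid q$, the terms with $e\mid d$ form a function of level $q/e$. They do not contribute to $\mathcal P_k$, because $\psi$ is new. By Möbius inversion we may keep only the terms with $(d,q)=1$. These give $\zeta^{(q)}(1+2s)$ times the Eisenstein series for the cusp $\infty$ of $\Gamma_0(q)$. Unfolding it yields
$$\mathcal P_k(s_1,s_2)=c\,\frac{q^{1/2+s_2}}{\nu(q)}L(\tfrac12+s_2+s_1,\pi)L(\tfrac12+s_2-s_1,\pi)\Psi_k(s_1,s_2), \tag{8.2}$$
where $|c|>0$ is absolute and
$$\Psi_k=\Gamma_k(s_2)\int_{-\pi/2}^{\pi/2}f_{k,s_2}(\tau^{1/2}\sin\xi,\tau^{-1/2}\cos\xi)\int_{\mathbb R^\times}W(a(y)k_\xi)K_{s_1}(2\pi|y|)|y|^{s_2}d^\times y\,d\xi .$$
Here $k_\xi$ is the rotation with bottom row $(\sin\xi,\cos\xi)$. For bounded real parts with $\Re s_2\ge|\Re s_1|+\varepsilon$, Cauchy's inequality in $y$ gives
$$\Psi_k(s_1,s_2)\ll e^{O(|s_1|+|s_2|)}\tau^{\Re s_2-1/2}. \tag{8.3}$$

**A lower bound at the centre.** Put $\mathcal K(W')=\int W'(a(y))K_0(2\pi|y|)\,d^\times y$, where $K_0$ is now the Bessel function. Then $\mathcal K(V_\pi)$ is a positive absolute constant.

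By the support of $\phi$ and the formulas for $\mathsf e,\mathsf h,\mathsf f$ in §3, the vector $W'=k_\xi W-V_\pi$ has norm $\ll\eta+|\xi|T^2$. Its Sobolev norms are $X^{O(1)}$, so $W'(a(y))\ll X^{O(1)}|y|^{1/4}$ by [MV, §3.2]. Use this bound when $|y|$ is less than a large negative power of $X$, and Cauchy's inequality otherwise. We get
$$\mathcal K(k_\xi W)=\mathcal K(V_\pi)+O\big((\eta+|\xi|T^2)\log^2X\big).$$

Next, $\frac14(f_{2,0}+2f_{0,0}+f_{-2,0})(c,d)=d^2(c^2+d^2)^{-3/2}$. At the point $(\tau^{1/2}\sin\xi,\tau^{-1/2}\cos\xi)$ this is nonnegative and $\ll\tau^{1/2}(1+\tau|\xi|)^{-3}$. Its integral over $\xi$ is $\asymp\tau^{-1/2}$. Integrated against it, the error term above contributes $O(\tau^{-1/2}\eta\log^2X)$. Hence $\max_k|\Psi_k(0,0)|\gg\tau^{-1/2}$, and (8.2) gives
$$L(\tfrac12,\pi)^4\lesssim X\sum_k|\mathcal P_k(0,0)|^2 .$$
It therefore suffices to prove, for each $k$, that
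$$\sum_{\pi\in\mathcal F}L(\tfrac12,\pi)|\mathcal P_k(0,0)|^2\lesssim1. \tag{8.4}$$

**Decomposition into packets.** Put
$$I_\pi(Y_1,Y_2)=\frac1{(2\pi i)^2}\int_{(0)}\int_{(0)}s_1s_2e^{s_1^2+s_2^2}Y_1^{-s_1}Y_2^{-s_2}\mathcal P_k(s_1,s_2)\,ds_1ds_2 .$$
This changes sign under $Y_i\mapsto1/Y_i$. Apply Mellin inversion and differentiate at $s_1=s_2=0$ to get
$$\mathcal P_k(0,0)=4\int_1^\infty\!\!\int_1^\infty I_\pi(Y_1,Y_2)\log Y_1\log Y_2\,\frac{dY_1}{Y_1}\frac{dY_2}{Y_2}. \tag{8.5}$$

For $Y_1,Y_2\ge1$ we have $I_\pi=\int\psi\,\Theta$, where $\Theta=\mathcal E_1\cdot w\mathcal E_2$ and the $\mathcal E_i$ are packets of heights $Y_i$ that do not depend on $\pi$. By (8.1), Proposition 7.1 and Minkowski's inequality, the range $Y_1Y_2\le\sqrt X$ contributes $\lesssim1$ to (8.4).

In the range $Y_1Y_2>\sqrt X$, put $z_1=s_2+s_1$ and $z_2=s_2-s_1$. Then
$$X^{s_2}Y_1^{-s_1}Y_2^{-s_2}=M_1^{z_1}M_2^{z_2},\qquad M_1=\Big(\frac X{Y_1Y_2}\Big)^{1/2}<X^{1/4},\qquad M_2=\Big(\frac{XY_1}{Y_2}\Big)^{1/2}.$$
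Move $z_2$ to the line $\Re z_2=\varepsilon$. Move $z_1$ far to the right and expand $L(\frac12+z_1,\pi)$ as a Dirichlet series. By (8.2) and (8.3), the terms with $n>X^{1/4+\varepsilon}$ are negligible. For the other terms move back to $\Re z_1=2\varepsilon$.

Since $M_1^{2\varepsilon}M_2^\varepsilon\le X^{2\varepsilon}(Y_1Y_2)^{-\varepsilon/2}$, the integral over $Y_1,Y_2$ converges. So this range contributes to (8.5) an amount
$$\lesssim X^{-1/2}\iint\big(1+|S_\pi(t_1)|\big)\,|L(\tfrac12+\varepsilon+it_2,\pi)|\,e^{-|t_1|-|t_2|}dt_1dt_2,\qquad S_\pi(t)=\sum_{n\le X^{1/4+\varepsilon}}\frac{\lambda_\pi(n)}{n^{1/2+2\varepsilon+it}} .$$
By (3.4) and (3.5) with $B=Q=q$,
$$\sum_{\pi\in\mathcal F}(1+|S_\pi(t)|)^8\lesssim X,\qquad\sum_{\pi\in\mathcal F}|L(s,\pi)|^4\lesssim|s|^3X\quad(\Re s\ge\tfrac12).$$
Hölder's inequality with exponents $4,4,2$ shows that this range contributes $\lesssim X^{-1}X^{1/4}X^{1/4}X^{1/2}=1$ to (8.4).

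This proves (8.4). Hence $\sum_{\pi\in\mathcal F}L(\frac12,\pi)^5\lesssim X$, and summing over dyadic $T$ completes the proof of Theorem 3. ∎
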